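\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\B{\mathbb{B}}
\def\PP{\mathbb{P}}
\def\U{\mathcal{U}}
\def\HH{\mathcal{H}}
\def\hh{\mathfrak{h}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Fefferman's theorem in every Levi signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a proper holomorphic map between relatively compact domains with Levi non-degenerate boundaries extends smoothly to the boundary. The signature and the ambient complex manifolds are arbitrary, and the map may even be meromorphic. The CR structure of the boundary is therefore a bimeromorphic invariant of the domain. As a corollary, such maps are determined by their 2-jet at one boundary point.
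\end{abstract}

\maketitle

Since H. Poincar\'e \cite{Poincare}, one tries to tell domains apart by looking at their boundaries. The natural class of boundaries for this purpose consists of the Levi non-degenerate hypersurfaces, of any signature. Their local equivalence problem was solved by N. Tanaka \cite{Tanaka} and by S.S. Chern and J.K. Moser \cite{CM}. L. Blanc-Centi \cite{BC} parametrized the stationary discs glued to small deformations of any hyperquadric, and obtained from them a local version of the circular representation of L. Lempert \cite{L1}. All these objects are invariant under maps \emph{defined on the hypersurface}. They become invariants of the domain only when one knows that biholomorphisms of the interior extend to the boundary.

For strictly pseudoconvex domains in $\C^n$ this is the theorem of C. Fefferman \cite{Fefferman}. It has been generalized to proper maps, to large classes of weakly pseudoconvex domains and to Stein manifolds; see \cite{BBC} and the survey \cite{PSS}. A compact hypersurface of indefinite signature, however, never lies in a Stein manifold, and in general manifolds the situation is different. D. Barrett \cite{Barrett} found biholomorphic domains whose smooth, Levi degenerate boundaries are inequivalent. A negative Levi eigenvalue forces functions to extend, but not maps. If the target is compact K\"ahler, a theorem of S. Ivashkovich \cite{Iv1} gives a meromorphic extension, which could a priori have indeterminacy points on the boundary. For general targets even meromorphic extension fails \cite{Kato,Iv2}. Finally, a boundary of indefinite signature may contain rational or entire curves, and then the usual estimates of the Kobayashi metric are lost.

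We show that Fefferman's theorem nevertheless holds for the whole class of hypersurfaces considered by Chern and Moser. By a \emph{Levi non-degenerate domain} we mean a relatively compact domain, in a complex manifold of dimension $n\ge2$, whose boundary is a $\mathcal C^\infty$ hypersurface with non-degenerate Levi form at every point.

\begin{theorem}\label{main}
Let $\Omega\subset X$ and $\Omega'\subset X'$ be Levi non-degenerate domains in arbitrary complex manifolds of the same dimension. Let $f:\Omega\to\Omega'$ be a proper holomorphic map, or more generally a proper meromorphic map.

Then $f$ is holomorphic near $\partial\Omega$ and extends smoothly to $\partial\Omega$. The extension is a local CR diffeomorphism from $\partial\Omega$ to $\partial\Omega'$ which preserves the Levi signature. Moreover, $f$ extends holomorphically across every component of $\partial\Omega$ which is not strictly pseudoconvex.
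\end{theorem}

When the Levi form is definite, the theorem quickly reduces to classical results. The new case is that of indefinite signature. There, Theorem \ref{main} is not a consequence of a Hartogs phenomenon: in Section \ref{s:U} we describe an injective, non-proper holomorphic map between two such domains which extends neither continuously nor meromorphically.

The idea of the proof is to work on the graph of $f$, and to pair the convex directions of the source with the concave directions of the target. This is the exchange of coordinates known in operator theory as the Potapov--Ginzburg transform. It produces functions with $n+1$ positive Levi eigenvalues on $X\times X'$, to which the maximum principle for $q$-plurisubharmonic functions \cite{HM} applies. We obtain a Hopf lemma and a mass estimate of Chern--Levine--Nirenberg type \cite{CLN}. These imply that $f$ extends outside a thin subset of the boundary. The main difficulty is to remove this subset. For this we use the Chern--Moser connection along paths of finite length, as in the study of boundaries of Cartan geometries \cite{Schmidt,Frances}. We show that a singular point would produce infinitely many disjoint pieces of the graph, each carrying a definite amount of the mass.

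As a corollary, bimeromorphic Levi non-degenerate domains have CR diffeomorphic boundaries, and the equivalence is determined by a 2-jet.

Section \ref{s:Prelim} fixes the notation and states the results that we quote. Theorem \ref{main} is proved, in a local form, in Section \ref{s:Proof}. Section \ref{s:U} contains the applications and the example. The proofs of two technical lemmas are postponed to the Appendices.

\section{Preliminaries}\label{s:Prelim}

Let $M=\{\rho=0\}$ be a smooth hypersurface bounding $D=\{\rho<0\}$ in a complex manifold of dimension $n$, and let $HM$ be its complex tangent bundle. We say that $M$ has \emph{signature} $(p,q)$ at $a$ if the Levi form of $\rho$ on $H_aM$ has $p$ positive and $q$ negative eigenvalues. Here $p+q=n-1$ always, and $q=0$ means strict pseudoconvexity. We set $\delta=-\rho$ and
$$s=1-e^{-K\delta},\qquad t=e^{K\delta}-1 .$$
Both functions are comparable to $\delta$. For $K$ large, the full Levi form of $-s$ at $a$ has $p+1$ positive eigenvalues, and that of $t$ has $q+1$. Primes refer to the corresponding objects in the target. The letters $c,C$ denote positive constants which may change from line to line.

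\begin{definition}
A \emph{meromorphic map} $f$ from $D$ to $\Omega'$ is given by its graph, an analytic set $V\subset D\times\Omega'$ of pure dimension $n$ whose projection $\pi:V\to D$ is a proper modification. The map is \emph{proper} if the projection $V\to\Omega'$ is proper, and \emph{bimeromorphic} if this projection is a proper modification.
\end{definition}

\begin{lemma}\label{max}
Let $S$ be an analytic subset of a manifold of dimension $N$, with $\dim_xS\ge d\ge1$. If the Levi form of a smooth function $u$ has at least $N-d+1$ positive eigenvalues at $x$, then $u_{|S}$ has no local maximum at $x$.
\end{lemma}

\begin{proof}
The function $u$ is strictly plurisubharmonic on a germ of submanifold of dimension $N-d+1$ through $x$. This germ meets $S$ in a set of positive dimension, which contains a non-constant holomorphic disc centered at $x$.
\end{proof}

We will use the following known results.

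\begin{itemize}
\item[(B)] \cite{Bishop,Chirka} A sequence of analytic sets of pure dimension $n$, with locally bounded volumes, has a subsequence converging as currents to an effective analytic cycle. Every limit point of this subsequence lies in the support of the cycle.
\item[(L)] \cite{BCT} If the Levi form of a smooth hypersurface has eigenvalues of both signs at $a$, then every CR distribution is, near $a$, the restriction of a holomorphic function.
\item[(PT)] \cite{PT} A non-constant continuous CR map between $\mathcal C^\infty$ strictly pseudoconvex hypersurfaces of $\C^n$ is of class $\mathcal C^\infty$.
\end{itemize}

We also need the Chern--Moser connection, written in a local gauge. Let $\langle\cdot,\cdot\rangle$ be a hermitian form of signature $(p+1,q+1)$ on $\C^{n+1}$, linear in the first variable. Let $e_0\ne0$ be a null vector, and let $P\subset SU(p+1,q+1)$ be the stabilizer of the line $\C e_0$. The space $\hh=e_0^\perp/\C e_0$ inherits a form of signature $(p,q)$.

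\begin{prop}[\cite{CM,Tanaka}, see also \cite{CS}]\label{cartan}
Near each of its points, a hypersurface $M$ of signature $(p,q)$ carries a smooth $1$-form $A$ with values in $\mathfrak{su}(p+1,q+1)$, with the following properties.
\begin{enumerate}
\item The map $v\mapsto A(v)e_0 \bmod \C e_0$ is injective on $T_zM$, and restricts to a complex isomorphism from $H_zM$ onto $\hh$.
\item Let $g$ be a CR diffeomorphism between open subsets of $M$ and $M'$, on which $A$ and $A'$ are defined, and assume that $g$ preserves the co-orientation. Then locally there is a smooth $P$-valued function $h$, canonically determined by $g$ up to an $(n+1)$-th root of unity, such that
$$dh=h\,(g^*A')-A\,h .$$
\end{enumerate}
\end{prop}

By (1), we have $\langle Ae_0,e_0\rangle=i\theta$, where $\theta$ is a real $1$-form on $M$ with kernel $HM$.

\section{Proof of Theorem \ref{main}}\label{s:Proof}

We prove the following statement, which is local in the source and contains Theorem \ref{main}.

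\begin{theorem}\label{local}
Let $M=\{\rho=0\}$ be a smooth Levi non-degenerate hypersurface in a complex manifold $X$ of dimension $n\ge2$, and let $D=\{\rho<0\}$. Let $\Omega'\subset X'$ be a Levi non-degenerate domain of dimension $n$, with boundary $M'$. Let $f$ be a meromorphic map from $D$ to $\Omega'$ whose graph has no limit point in $M\times\Omega'$.

Then $f$ is holomorphic near $M$ and smooth up to $M$, and $f:M\to M'$ is a local CR diffeomorphism preserving the signature. Moreover, $f$ extends holomorphically across each point of $M$ at which $q\ge1$.
\end{theorem}

We fix hermitian metrics on $X$ and $X'$. Let $V$ be the graph of $f$, and set $E=\overline V\setminus V$. The hypothesis and the properness of $\pi$ give $E\subset M\times M'$. Equivalently:
\begin{equation}\label{P}
\text{on $V$, over compact subsets of $X$,}\qquad \delta\to0\iff\delta'\to0 .
\end{equation}

\subsection{The graph near the boundary}\label{subs:graph}

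We fix $(a,a')\in E$ and work in a product of charts. The first two lemmas use only \eqref{P} and the dimension of $V$, so that source and target play symmetric roles. We fix linear subspaces $L$ and $L'$, of dimensions $p+1$ and $q'+1$, on which the Levi forms of $-s$ and $t'$ respectively are positive definite at all points near $a$ and $a'$.

\begin{lemma}\label{signature}
The signatures of $M$ at $a$ and of $M'$ at $a'$ are equal.
\end{lemma}

\begin{proof}
By symmetry, it suffices to exclude $q'>q$. In this case $p\ge1$. Pick $x_k=(z_k,z_k')\in V$ tending to $(a,a')$. Choose a $p$-dimensional subspace of $\ker\partial\rho(z_k)$ on which the Levi form is uniformly positive, and bend it so as to cancel the pluriharmonic quadratic terms of $\rho$. We get a $p$-dimensional complex submanifold $\Sigma_k\ni z_k$, of size independent of $k$, on which $\rho$ is strictly plurisubharmonic and
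$$\rho(z)\ge\rho(z_k)+c|z-z_k|^2.$$
On $\Sigma_k\cap D$ we therefore have $\delta\le\delta(z_k)$ and $|z-z_k|^2\le\delta(z_k)/c$.

Let $B_k'$ be the ball of small fixed radius $R$ centered at $z_k'$. The set $S_k=V\cap(\Sigma_k\times B_k')$ has dimension at least $p$ at each of its points. Consider
$$u=t'+\varepsilon_k\rho-\eta|z'-z_k'|^2 .$$
Here $\eta>0$ is fixed, and so small that the Levi form of $t'-\eta|z'|^2$ is positive on $L'$. The number $\varepsilon_k>0$ is so small that $u(x_k)>0$.

On the set $S_k\cap\{u\ge u(x_k)\}$ we have $t'\ge u(x_k)+\eta|z'-z_k'|^2$. By \eqref{P}, this set stays away from $E$, and for $k$ large it also stays away from $\{|z'-z'_k|=R\}$. Hence it is compact, and $u_{|S_k}$ has a maximum. But $\Sigma_k\times B_k'$ has dimension $n+p$, and the Levi form of $u$ has at least $p+q'+1\ge n+1$ positive eigenvalues on it. This contradicts Lemma \ref{max}.
\end{proof}

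Consequently, the subspace $W=L\times L'$ of $\C^{2n}$ has dimension $n+1$.

\begin{lemma}\label{hopf}
We have $c\,\delta\le\delta'\le C\delta$ on $V$ near $(a,a')$.
\end{lemma}

\begin{proof}
Let $\B$ be a small ball centered at $(a,a')$. Let $\chi\ge0$ be a smooth function equal to $0$ on $\frac12\B$ and to $1$ outside $\frac34\B$. Fix $\eta>0$ so small that, for every $\lambda\ge1$, the Levi form of
$$u=t'-\lambda s-\eta\chi$$
is positive on $W$ throughout $\B$. On $E$ we have $u\le0$. On $V\cap\partial\B\cap\{t'\ge\eta\}$, the function $s$ is bounded below by \eqref{P}. Hence $u\le0$ on $V\cap\partial\B$ if $\lambda$ is large. Lemma \ref{max} now gives $u\le0$ on $V\cap\B$, so that $t'\le\lambda s$ on $V\cap\frac12\B$. The other inequality follows by symmetry.
\end{proof}

We denote by $dv$ the volume measure of $V$, and by $|du|$ the norm of the differential of $u_{|V}$ at regular points of $V$.

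\begin{lemma}\label{mass}
There is a neighborhood $\U$ of $(a,a')$ such that, for all $0<\varepsilon<1$,
$$\int_{V\cap\U}dv\le C,\qquad \int_{V\cap\U\cap\{\delta<\varepsilon\}}|d\rho|^2\,dv\le C\varepsilon .$$
\end{lemma}

\begin{proof}
Shrink $\B$ so that Lemma \ref{hopf} holds on it, choose $\chi$ as above, and set $\U=\frac12\B$. For $\kappa>0$ small, the function $\psi=t'-\kappa s$ is comparable to $\delta$ on $V\cap\B$. For $\eta>0$ small, the Levi form of $u=\psi-\eta\chi$ is uniformly positive on $W$.

Let $\ell:\C^{2n}\to\C^{n-1}$ be a linear map with kernel $W$. Set $\alpha=dd^c|\ell|^2$ and $\omega=dd^c|x|^2$. Then $dd^cu\ge c_1\omega-C_1\alpha$ on $\B$. Consider the closed positive form
$$\Theta=(\alpha+\mu\omega)^{n-1},\qquad \mu=c_1/(nC_1).$$
On any complex $n$-plane, the eigenvalues $\alpha_1,\dots,\alpha_n\ge0$ of $\alpha$ with respect to $\omega$ include a zero. Therefore, on such a plane,
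$$(c_1\omega-C_1\alpha)\wedge\Theta=\frac1n\prod_{j}(\alpha_j+\mu)\sum_{j}\frac{c_1-C_1\alpha_j}{\alpha_j+\mu}\;\omega^n\ \ge\ \frac{\mu^n}{n}\Big(\frac{c_1}{\mu}-(n-1)C_1\Big)\omega^n .$$
So $dd^cu\wedge\Theta\ge c\,dv$ on $V\cap\B$. Clearly $du\wedge d^cu\wedge\Theta\ge c|du|^2dv$ as well.

Let $\varphi$ be a smooth convex function which vanishes near $(-\infty,0]$ and satisfies $0\le\varphi'\le1$. Let $\beta\ge0$ be a test function on $\B$ equal to $1$ on $\frac78\B$. The support of $\beta\,\varphi(u)$ meets $V$ in a compact set, and the current of integration on $V$ is closed. Thus
$$\int_V\beta\,dd^c\varphi(u)\wedge\Theta=\int_V\varphi(u)\,dd^c\beta\wedge\Theta .$$
The integrand on the right is supported in $V\cap\bar\B\cap\{\psi\ge\eta\}$, a fixed compact subset of $V$. Hence, with $C$ independent of $\varphi$,
$$\int_{V\cap\U}\big(\varphi'(\psi)+\varphi''(\psi)|d\psi|^2\big)\,dv\le C .$$
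Letting $\varphi'$ increase to $1$ on $(0,\infty)$, we get the first estimate. Letting $\varphi''$ approach $1/\varepsilon$ on $(0,\varepsilon)$, we get
$$\int_{V\cap\U\cap\{\psi<\varepsilon\}}|d\psi|^2dv\le C\varepsilon .$$
We apply this with two different values of $\kappa$. The difference of the two functions $\psi$ is a non-zero multiple of $s$, and the second estimate follows.
\end{proof}

\begin{remark}\label{unif}
Since $\overline{\Omega'}$ is compact, the fiber of $E$ over $a$ is compact and non-empty. Covering it by finitely many neighborhoods, we see that Lemmas \ref{hopf} and \ref{mass} hold on $\pi^{-1}(N\cap D)$ for some neighborhood $N$ of $a$.
\end{remark}

\begin{remark}\label{diffeo}
Suppose that $f$ is smooth up to $M$ near some point. Then $\rho'\circ f=\lambda\rho$ with $\lambda$ smooth, and $c\le\lambda\le C$ by Lemma \ref{hopf}. So $f$ is transversal to $M'$, and it multiplies the Levi form by $\lambda$. Since the Levi form is non-degenerate, $f:M\to M'$ is a local CR diffeomorphism, and it preserves the co-orientation. It only remains to prove the regularity statements in Theorem \ref{local}.
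\end{remark}

\subsection{Definite signature}\label{subs:definite}

Assume that $p=0$ or $q=0$ at $a$. By Lemma \ref{signature}, the cluster set of $f$ at $a$ lies in the union of those components of $M'$ which have the same signature. Near this compact set, one of the functions $\phi=\pm\rho'+K\rho'^2$ is strictly plurisubharmonic. The fibers of $\pi$ over points close to $a$ are therefore finite, and $f$ is holomorphic on $D$ near $a$.

We now use an argument of N. Sibony \cite{Sibony}. Let $g$ be the restriction of $f$ to a linear disc of radius $c\,\delta(z)$ centered at $z$, parametrized by the unit disc. By Lemma \ref{hopf}, $|\phi\circ g|\le\eta:=C\delta(z)$. Let $\xi$ be a smooth non-decreasing function with $\xi(y)=y$ for $y\le\frac12$ and $\xi(y)=1$ for $y\ge1$. For a constant $K_1$ independent of $z$, the function
$$u=\log\xi\big(|z'-g(0)|^2/\eta\big)+K_1\phi/\eta$$
is plurisubharmonic near the image of $g$; its first term is extended by $0$ outside the chart. Then $u(g(\zeta))-\log|\zeta|^2$ is subharmonic and bounded above by $K_1$, which gives $|g'(0)|^2\le e^{2K_1}\eta$.

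Thus $|df|\le C\delta^{-1/2}$, and $f$ extends continuously to $M$ near $a$. In particular $f$ takes its values in a chart. If $p=0$, its components extend holomorphically across $M$ by the Hartogs--Levi theorem. If $q=0$, the boundary value of $f$ is a non-constant CR map, so $f$ is smooth up to $M$ by (PT).

\subsection{Indefinite signature}\label{subs:indefinite}

We may now assume that $M$ has constant signature, with $p\ge1$ and $q\ge1$. A point of $M$ is \emph{regular} if $f$ extends to a neighborhood of it as a holomorphic map into $X'$. Let $M_0$ be the open set of regular points, and $Z=M\setminus M_0$. We have to show that $Z$ is empty. The following lemma is proved in Appendix \ref{s:A}.

\begin{lemma}\label{thin}
The set $Z$ has measure zero in $M$. Moreover, if $Y$ is a smooth section of $HM$ over an open subset of $M$, the union of the integral curves of $Y$ which meet $Z$ has measure zero.
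\end{lemma}

\subsubsection{The regular part of the boundary of the graph}
Let $E_0\subset E$ be the graph of $f$ over $M_0$. It is an embedded submanifold of $M\times M'$ of dimension $2n-1$. We endow it with the induced Riemannian metric, with volume measure $dv_0$. Distances and balls in $E_0$ always refer to the length of paths contained in $E_0$.

Fix $(a,a')\in E$ and a small neighborhood $\U$ of this point. We assume that Lemmas \ref{hopf} and \ref{mass} hold on $\U$, and that the forms $A$ and $A'$ of Proposition \ref{cartan} are defined near its closure. We regard $A$, $A'$, $\theta$, $\theta'$ as forms on $M\times M'$, and denote by $|\theta|$ the norm of the restriction of $\theta$ to $TE_0$.

Near $E_0$, the set $V$ is a manifold with boundary. Divide the second estimate of Lemma \ref{mass} by $\varepsilon$, and let $\varepsilon\to0$. The coarea formula gives $\int_{E_0\cap\U}|d\rho|\,dv_0\le C$. Since $\theta$ is a smooth multiple of $d^c\rho$ on $M$, we obtain
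\begin{equation}\label{flux}
\int_{E_0\cap\U}|\theta|\,dv_0<\infty .
\end{equation}

By Remark \ref{diffeo} and Proposition \ref{cartan}, there is a $P$-valued function $h$ on $E_0\cap\U$, defined up to a root of unity, such that
\begin{equation}\label{ode}
dh=hA'-Ah .
\end{equation}
The forms $A$ and $A'$ are bounded on $M\times M'$ near $\overline\U$. Thus, along any path in $E_0\cap\U$,
\begin{equation}\label{lip}
\text{the variation of $\log\|h\|$ is at most $C$ times the length of the path.}
\end{equation}
Write $he_0=\sigma e_0$, and set $y=Ae_0$ and $y'=A'e_0$. Applying \eqref{ode} to $e_0$, we get
\begin{equation}\label{e0}
h\,y'(v)=\sigma\,y(v)+d\sigma(v)\,e_0,\qquad v\in TE_0 .
\end{equation}
Since $h$ preserves the hermitian form, pairing \eqref{e0} with $he_0$ gives $\theta'=|\sigma|^2\theta$ on $E_0$. Hence $|\sigma|^2$ is comparable to the function $\lambda$ of Remark \ref{diffeo}:
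\begin{equation}\label{sigma}
c\le|\sigma|\le C\quad\text{on }E_0\cap\U .
\end{equation}
Moreover $\|h^{-1}\|\le C\|h\|$. So \eqref{e0} and Proposition \ref{cartan}(1) imply
\begin{equation}\label{df}
|df_{|TM}|\le C\|h\| .
\end{equation}

\begin{lemma}\label{closed}
If $x_k\in E_0$ converges to $(b,b')\in\U$ and $\|h(x_k)\|$ is bounded, then $(b,b')\in E_0$.
\end{lemma}

\begin{proof}
Write $x_k=(z_k,f(z_k))$, and let $B'$ be a small coordinate ball centered at $b'$. By \eqref{lip}, \eqref{df} and a continuity argument, there are constants $\varepsilon>0$ and $C_2$ with the following property. For $k$ large, along every path in $M_0$ of length at most $\varepsilon$ starting at $z_k$, the map $f$ takes its values in $B'$ and satisfies $|df_{|TM}|\le C_2$.

Let $Y_1,\dots,Y_{2n-2}$ be a frame of $HM$ near $b$, with $Y_{n-1+j}=JY_j$. Since $HM$ is a contact distribution, Chow's theorem gives a neighborhood $N$ of $b$ in $M$ in which any two points are joined by a concatenation of integral curves of the $\pm Y_j$, of total length less than $\varepsilon/2$.

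Fix $k$ large, and join $z_k$ in this way to a given point $z\in N\cap M_0$. Now move the starting point slightly inside $M_0$, keeping the same fields and the same times. By Lemma \ref{thin}, for almost every starting point the resulting path avoids $Z$. Its endpoint is as close to $z$ as we wish. Hence $f(N\cap M_0)\subset\overline{B'}$, and $|df_{|TM}|\le C_2$ on $N\cap M_0$.

In particular $f$ defines an element of $L^\infty(N,\C^n)$. By Lemma \ref{thin} again, $f$ is smooth, with bounded derivative, along almost every integral curve of $Y_j$ in $N$. So its distributional derivative along $Y_j$ is equal to the pointwise one, and $f$ is a CR distribution on $N$.

By (L), there is a holomorphic map $F$ near $b$ which coincides with $f$ on $M_0$. We have $F(b)=\lim f(z_k)=b'$, so $F$ may be viewed as a map into $X'$. It agrees with $f$ near each regular point close to $b$, hence on a connected one-sided neighborhood of $b$. Thus $b$ is regular and $f(b)=b'$.
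\end{proof}

The next lemma, proved in Appendix \ref{s:B}, gives a lower bound which does not depend on the size of $h$.

\begin{lemma}\label{lower}
For every $R>0$ there is $c(R)>0$ such that, whenever a closed ball $\bar B(x,R)$ of $E_0$ is compact and contained in $\U$,
$$\int_{B(x,R)}|\theta|\,dv_0\ge c(R).$$
\end{lemma}

\subsubsection{End of the proof}
Suppose that $a\in Z$. Since $M_0$ is dense and $M'$ is compact, there is a sequence $x_k\in E_0$ converging to some point $(a,a')\in E$. We choose $\U$ as above. By Lemma \ref{closed}, $\|h(x_k)\|\to\infty$.

For $R$ small and $k$ large, the balls $\bar B(x_k,R)$ lie in a fixed compact subset of $\U$. By \eqref{lip}, on the $k$-th ball the function $\log\|h\|$ differs from $\log\|h(x_k)\|$ by at most $CR$. This has two consequences. First, by Lemma \ref{closed}, all limit points of each ball belong to $E_0$, so each ball is compact. Second, after extracting a subsequence, the balls are pairwise disjoint.

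Lemma \ref{lower} then gives $\int_{E_0\cap\U}|\theta|\,dv_0=\infty$, which contradicts \eqref{flux}. Hence $Z=\emptyset$. This proves Theorem \ref{local}, and Theorem \ref{main}. \qed

\section{Uniqueness property}\label{s:U}

Applying Theorem \ref{main} to a map and to its inverse, we see that the boundary is determined by the interior.

\begin{cor}\label{bim}
A bimeromorphic map between Levi non-degenerate domains is biholomorphic near the boundaries, and induces a CR diffeomorphism between them. In particular, the signature and the Chern--Moser invariants of $\partial\Omega$ are bimeromorphic invariants of $\Omega$.
\end{cor}

\begin{cor}
The critical set of a proper holomorphic map between Levi non-degenerate domains of the same dimension is compact.
\end{cor}

The uniqueness theorem of \cite{BC} concerns biholomorphisms defined on both sides of a hypersurface close to a hyperquadric. For proper maps, no regularity at the boundary has to be assumed.

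\begin{theorem}\label{unique}
Let $\Omega$ and $\Omega'$ be Levi non-degenerate domains of dimension $n$. Two proper meromorphic maps from $\Omega$ to $\Omega'$ which have the same $2$-jet at one point of $\partial\Omega$ are equal.

If $\partial\Omega$ is connected, the group of bimeromorphic self-maps of $\Omega$ is isomorphic to a subgroup of a Lie group of dimension at most $n^2+2n$.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, the two maps $f_1,f_2$ restrict to local CR diffeomorphisms of the boundaries. The germ $f_2^{-1}\circ f_1$ at the given point has the $2$-jet of the identity. It is therefore the identity on $\partial\Omega$; see \cite{CM}, and \cite{BB} for the smooth case. So $f_1=f_2$ on an open piece of the boundary, hence on $\Omega$.

By Corollary \ref{bim} and the first part, bimeromorphic self-maps embed in the group of co-orientation preserving CR automorphisms of $\partial\Omega$. This group preserves the Chern--Moser parallelism on a connected manifold of dimension $n^2+2n$. Hence it is a Lie group of at most this dimension \cite{Kob}.
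\end{proof}

We end by showing that properness cannot be replaced by injectivity. The construction is in the spirit of the examples of M. Kato \cite{Kato}.

\begin{prop}
There are Levi non-degenerate domains $\Omega,\Omega'$ of signature $(1,1)$ in compact threefolds, and an injective holomorphic map $j:\Omega\to\Omega'$ with dense image, which extends neither continuously nor meromorphically to some point of $\partial\Omega$.
\end{prop}

\begin{proof}
The map $T=\mathrm{diag}(8,2,\frac12,\frac18)$ preserves the domain
$$G=\{\Re(x_0\bar x_3+x_1\bar x_2)>0\}\subset\PP^3,$$
whose boundary is a hyperquadric of signature $(1,1)$. The group generated by $T$ acts freely, properly and cocompactly on each of the open sets
$$D_1=\{x_0\ne0\}\setminus\{[1:0:0:0]\},\qquad D_2=\{(x_0,x_1)\ne0,\ (x_2,x_3)\ne0\}.$$
Note that $G\subset D_2$. Set $\Omega=(G\cap D_1)/\langle T\rangle\subset D_1/\langle T\rangle$ and $\Omega'=G/\langle T\rangle\subset D_2/\langle T\rangle$. Let $j$ be induced by the inclusion. Its image is the complement of the hypersurface $\{x_0=0\}$.

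For $(u,b,c)$ near $(1,1,0)$ and $k$ large, the point $x^k=[1:u:4^{-k}ub:16^{-k}uc]$ lies in $G\cap D_1$, and
$$T^{-k}x^k=[4^{-k}u^{-1}:1:b:c].$$
So the cluster set of $j$ at $[1:1:0:0]$ contains all the points $[0:1:b:c]$ with $(b,c)$ near $(1,0)$, and $j$ has no continuous extension there. Furthermore, as $k$ varies, these formulas parametrize infinitely many disjoint pieces of the graph whose volumes are bounded below. The graph thus has infinite volume over every neighborhood of $[1:1:0:0]$, which rules out a meromorphic extension.
\end{proof}

\appendix

\section{Proof of Lemma \ref{thin}}\label{s:A}

The statement is local. We work in a small coordinate neighborhood of a point of $M$, over which Lemma \ref{mass} holds (Remark \ref{unif}). For $b\in M$ and $r>0$ small, set
$$Q(b,r)=\{z:\ |z-b|<r,\ |\partial\rho_b(z-b)|<r^2\}.$$
The following properties are immediate:
\begin{itemize}
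\item $|\delta|\le Cr^2$ on $Q(b,r)$;
\item $M\cap Q(b,r)$ has measure at most $Cr^{2n}$;
\item if $Q(b,r)$ meets $Q(b_1,r)$, then $Q(b,r)\subset Q(b_1,Cr)$.
\end{itemize}
Define a measure on $D$ by
$$\nu_r(S)=\int_{\pi^{-1}(S)}\big(1+r^{-2}|d\rho|^2\big)\,dv .$$
By Lemma \ref{mass}, for each constant $C_3$ the mass $\nu_r(\{\delta\le C_3r^2\})$ is bounded independently of $r$.

\begin{lemma}\label{eps}
There is $\varepsilon_0>0$ such that $\nu_r(Q(b,r))\ge\varepsilon_0r^{2n-2}$ for all $b\in Z$ in a given compact set and all small $r$.
\end{lemma}

\begin{proof}
Otherwise there are $b_k\in Z$ and $r_k\to0$ with $\nu_{r_k}(Q(b_k,r_k))=o(r_k^{2n-2})$. We may assume that $b_k$ converges. Choose holomorphic coordinates $(z,w)\in\C^{n-1}\times\C$ centered at $b_k$, converging as $k\to\infty$, in which
$$\rho=-\Im w+\mathcal L_k(z)+O\big(|z|^3+|w||z|+|w|^2\big),$$
where $\mathcal L_k$ is a hermitian form. Dilate $z$ by $(cr_k)^{-1}$ and $w$ by $(cr_k)^{-2}$. Suitable multiples of $\rho$ then converge to $-\Im w+\mathcal L(z)$. Since $q\ge1$, there is a vector $e$ with $\mathcal L(e)<0$. The connected compact set
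$$\mathcal K=\{(\zeta e,i):|\zeta|\le1\}\cup\{(\zeta e,i\tau):|\zeta|=1,\ 0\le\tau\le1\}$$
lies in $\{\Im w>\mathcal L(z)\}$. Let $D_0$ be a connected neighborhood of $\mathcal K$, relatively compact in this domain. If $c$ is small and $k$ is large, $D_0$ corresponds to a subset of $D\cap Q(b_k,r_k)$. Let $V_k\subset D_0\times X'$ be the graph of $f$ in the dilated coordinates.

Let $\omega_0$ be the Euclidean form of the dilated coordinates, and let $\omega_X$, $\omega'$ be the hermitian forms of $X$, $X'$. Before dilation, $dw$ differs from a multiple of $\partial\rho$ by $O(r_k)$ on $Q(b_k,r_k)$. Therefore
$$\omega_0\le Cr_k^{-2}\big(\omega_X+r_k^{-2}\,i\partial\rho\wedge\bar\partial\rho\big).$$
The square of $i\partial\rho\wedge\bar\partial\rho$ vanishes. So, for $0\le m\le n-1$,
$$\int_{V_k}\omega_0^m\wedge\omega'^{\,n-m}\le Cr_k^{-2m}\,\nu_{r_k}(Q(b_k,r_k))\longrightarrow0 .$$
The remaining term $\int_{V_k}\omega_0^n$ is the volume of $D_0$.

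By (B), a subsequence of $V_k$ converges to a cycle supported in $D_0\times\overline{\Omega'}$, on which $\omega'\wedge(\omega_0+\omega')^{n-1}$ vanishes. Each component of this cycle is thus of the form $D_0\times\{b'\}$. The projection of the cycle to $D_0$ has degree one, so there is only one component. By (B) again, for $k$ large $f$ maps a fixed neighborhood of $\mathcal K$ into a small coordinate ball centered at $b'$. In particular $f$ is holomorphic there.

By Hartogs' theorem, $f$ extends to a map $F$, with values in the same ball, on a thin product neighborhood $N$ of $\{(\zeta e,i\tau):|\zeta|\le1,\ 0\le\tau\le1\}$. The set $N\cap D$ is connected, because $\rho$ decreases when $\Im w$ increases. So $F=f$ on $N\cap D$. Since $N$ contains the origin, $b_k$ is regular, a contradiction.
\end{proof}

Now let $Y$ be a section of $HM$, and let $Z_1$ be a compact subset of $Z$ in its domain. If $b\in Z_1$ and $|\tau|\le r$, the point $b_1=\exp(\tau Y)b$ lies in $Q(b,Cr)$, because $\partial\rho_b(Y)=0$. Hence $Q(b,r)\subset Q(b_1,C_4r)$ for some constant $C_4$. By Lemma \ref{eps}, $b_1$ belongs to
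$$Z(r)=\{b_1\in M:\ \nu_r(Q(b_1,C_4r))\ge\varepsilon_0r^{2n-2}\}.$$
For a fixed $z$, the set of those $b_1\in M$ with $z\in Q(b_1,C_4r)$ has measure at most $Cr^{2n}$. Fubini's theorem gives
$$\int_M\nu_r(Q(b_1,C_4r))\,db_1\le Cr^{2n}\,\nu_r(\{\delta\le Cr^2\})\le Cr^{2n}.$$
So $Z(r)$ has measure at most $Cr^2$. Since $Z_1\subset Z(r)$ for all small $r$, the set $Z$ has measure zero.

Finally, for a small fixed $\tau_0$, the set $\bigcup_{|\tau|\le\tau_0}\exp(\tau Y)Z_1$ is covered by the sets $\exp(jrY)Z(r)$, where $j$ is an integer with $|j|\le\tau_0/r$. Its measure is at most $Cr$ for all small $r$, hence zero. The union of the integral curves which meet $Z$ is covered by countably many images of such sets under the flow, so it has measure zero too. \qed

\section{Proof of Lemma \ref{lower}}\label{s:B}

We use the notation of Section \ref{subs:indefinite}. All constants are uniform on $E_0\cap\U$; in particular they do not depend on $h$. Set $\gamma=d\sigma/\sigma$, so that $\Re\gamma=d\log|\sigma|$. Since $h$ preserves the hermitian form, \eqref{e0} gives, for $v,u\in T_xE_0$,
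\begin{equation}\label{iso}
\langle y'(v),y'(u)\rangle-|\sigma|^2\langle y(v),y(u)\rangle=i|\sigma|^2\big(\theta(v)\overline{\gamma(u)}-\gamma(v)\theta(u)\big).
\end{equation}
Let $\HH\subset T_xE_0$ be the kernel of $\theta$. It is a complex subspace of $HM\times HM'$ of dimension $n-1$. Let $\tau\in T_xE_0$ be a unit vector orthogonal to $\HH$, so that $|\theta(\tau)|=|\theta|$.

\begin{lemma}\label{theta}
We have $|\theta|\ge c\,(1+|\Re\gamma|)^{-1}$.
\end{lemma}

\begin{proof}
We may assume that $|\theta|$ is small. By Proposition \ref{cartan}(1) and \eqref{sigma}, the left-hand side of \eqref{iso} defines a uniformly non-degenerate hermitian form $\Phi$ on $HM\times HM'\simeq\hh\times\hh$. By \eqref{iso}, the subspace $\HH$ is isotropic for $\Phi$. Having half the dimension, it is its own $\Phi$-orthogonal.

Since $\theta'=|\sigma|^2\theta$, we can write $\tau=\tau_0+O(|\theta|)$ with $\tau_0\in HM\times HM'$. The distance from $\tau_0$ to $\HH$ is at least $\frac12$. So there is a unit vector $v\in\HH$ with $|\Phi(v,\tau_0)|\ge c$. Multiplying $v$ by a complex number of modulus one, we may assume that $\Phi(v,\tau_0)$ is purely imaginary. With $u=\tau$, identity \eqref{iso} reads
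$$\Phi(v,\tau_0)+O(|\theta|)=-i|\sigma|^2\gamma(v)\theta(\tau).$$
Taking imaginary parts, we get $c\le C|\theta|(1+|\Re\gamma|)$.
\end{proof}

The size of $\gamma$ is controlled by a Lipschitz function. Let
$$\Gamma_x=\{(h(x)\xi,\xi):\xi\in\C^{n+1}\}\subset\C^{n+1}\times\C^{n+1},$$
and let $m(x)>0$ be the Euclidean distance from $(e_0,0)$ to $\Gamma_x$. This number does not change when $h$ is multiplied by a root of unity.

\begin{lemma}\label{m}
The function $m$ is uniformly Lipschitz along paths in $E_0\cap\U$. Moreover,
$$|\gamma|\le C/m\qquad\text{and}\qquad m\ge c\,(1+|\Re\gamma|)^{-2}.$$
\end{lemma}

\begin{proof}
If $d\xi=-A'\xi$ along a path, then $d(h\xi)=-A(h\xi)$ by \eqref{ode}. Thus $\Gamma_x$ is transported by a linear differential equation with bounded coefficients. This proves the first assertion.

By \eqref{e0}, for every unit vector $v\in T_xE_0$,
$$g(v):=\big(\sigma y(v),y'(v)\big)+d\sigma(v)\,(e_0,0)\in\Gamma_x .$$
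The first term is bounded, so $|d\sigma(v)|\,m\le C$. With \eqref{sigma}, this gives $|\gamma|\le C/m$.

With $u=v=\tau$, the left-hand side of \eqref{iso} is bounded, and the right-hand side equals $2|\sigma|^2\theta(\tau)\Im\gamma(\tau)$. Hence $|\Im\gamma(\tau)|\le C/|\theta|$. By Lemma \ref{theta}, we get $|g(\tau)|\le C(1+|\Re\gamma|)$.

The subspace $\Gamma_x$ is isotropic for the difference of the hermitian forms of the two factors. For this form, the product of $g(\tau)\in\Gamma_x$ with $(e_0,0)$ equals $i\sigma\theta(\tau)$. Therefore $|\theta|\le C|g(\tau)|\,m$, and the last inequality follows from Lemma \ref{theta}.
\end{proof}

Now let $\bar B(x,R)\subset\U$ be a compact ball. We first find a good point in it, as in Ekeland's principle \cite{Ekeland}. By \eqref{sigma}, for some constant $K_2=K_2(R)$, the function
$$\log|\sigma|+K_2\operatorname{dist}(x,\cdot)$$
attains its minimum on $\bar B(x,R)$ at a point $x_*\in B(x,R/2)$. At this point $|\Re\gamma|\le K_2$. From now on, the constants may depend on $R$.

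By Lemma \ref{m}, $m(x_*)\ge c$. Hence $m\ge c/2$ on a ball $B(x_*,R_1)\subset B(x,R)$ of uniform radius. On this ball $|\gamma|\le C$, and so $|\theta|\ge c$ by Lemma \ref{theta}. It remains to bound the volume of $B(x_*,R_1)$ from below.

Write $\hh=\hh_+\oplus\hh_-$ as an orthogonal sum of a positive and a negative subspace. Extend the projections $e_0^\perp\to\hh_\pm$ to linear maps $\xi\mapsto\xi_\pm$ on $\C^{n+1}$. Consider the smooth vector-valued $1$-form on $M\times M'$
$$\Lambda=(\theta,\,y_-,\,y'_+),\qquad\text{with values in }\R\times\hh_-\times\hh_+\simeq\R^{2n-1}.$$
On $\HH$, identity \eqref{iso} with $u=v$ reads
$$|\sigma|^2|y_+|^2+|y'_-|^2=|\sigma|^2|y_-|^2+|y'_+|^2 .$$
Thus $|\Lambda(v)|\ge c|v|$ for $v\in\HH$. Since $|\theta(\tau)|\ge c$, the same inequality holds, with a smaller constant, for all vectors tangent to $B(x_*,R_1)$.

In fixed local coordinates on $M\times M'$, let $\Psi$ be the linear map given by the value of $\Lambda$ at $x_*$. After decreasing $R_1$ by a uniform factor, we have
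$$c|v|\le|d\Psi(v)|\le C|v|$$
for all vectors tangent to $B(x_*,R_1)$. So $\Psi$ is a local diffeomorphism from this ball to $\R^{2n-1}$. The closed ball being compact, every segment of length less than $cR_1$ starting at $\Psi(x_*)$ can be lifted. The image of $B(x_*,R_1)$ therefore contains a Euclidean ball of radius $cR_1$, and the volume of $B(x_*,R_1)$ is bounded below. Since $|\theta|\ge c$ on this ball, Lemma \ref{lower} follows. \qed

\end{document}
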